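\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\let\C\relax
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Sp}{{\rm Spin}(7)}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\fa}{{\mathfrak a}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Fix}{Fix}
\renewcommand{\Re}{\operatorname{Re}}
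\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-invariance of the Cayley count]{Non-invariance of the count of Cayley submanifolds for $\Sp$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Cayley submanifold is a calibrated 4-dimensional submanifold of a $\Sp$-manifold. It has been hoped that counting Cayley submanifolds gives a deformation invariant, in analogy with Gromov--Witten theory.

We show that it does not. On a compact simply connected 8-manifold constructed by Joyce, we find a homology class $\alpha$ and a connected family of torsion-free structures with holonomy exactly $\Sp$ such that the following hold.
(1) For one member, $\alpha$ contains exactly one Cayley integral current. It is an embedded, rigid and unobstructed $S^1\times S^3$.
(2) For another member, $\alpha$ contains no Cayley current.
(3) Every class $\beta$ with $\beta\cdot\alpha\neq0$ has negative period for some member. Hence any deformation invariant count of Cayley submanifolds or of $\Sp$-instantons vanishes on all such classes.
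\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cayley submanifolds were introduced by Harvey and Lawson \cite{HL} as the submanifolds calibrated by the 4-form of a $\Sp$-structure. They can degenerate to singular objects, so we work with the following compact moduli space.

\begin{definition}
Let $M^8$ be a manifold with a $\Sp$-structure $\Phi$. A \emph{Cayley current} is a closed, locally integral 4-current on almost all of whose oriented tangent planes $\Phi$ is the volume form. If $M$ is compact and $\alpha\in H_4(M;\Z)$, denote by $\Mm(\Phi,\alpha)$ the set of Cayley currents in the class $\alpha$. A compact Cayley submanifold is \emph{nondegenerate} if the linearization of the Cayley equation is an isomorphism.
\end{definition}

Thus $\Mm(\Phi,\alpha)$ includes all immersed, singular, disconnected and multiply covered Cayley submanifolds in the class $\alpha$.

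\subsection*{Motivation}
The Cayley equation is elliptic \cite{McLean}, and if $d\Phi=0$ the volume of a solution is topological. For these reasons Donaldson and Segal \cite[Section 2.2]{DS}, following \cite{DT}, raised the hope of defining invariants of $\Sp$-manifolds by counting Cayley submanifolds or $\Sp$-instantons with signs. Kawai and Yamamoto \cite{KY} single out this problem as a motivation for their study of deformed Donaldson--Thomas connections, the mirror objects of Cayley submanifolds with anti-self-dual connections.

There are local reasons for caution. Joyce \cite{J3} described wall-crossing for special Lagrangian 3-folds, and Englebert \cite{En} smoothed negative double points of immersed Cayley submanifolds. A local transition does not decide the question, however. What is lost at a wall might reappear elsewhere in the manifold, or survive as a singular object which also has to be counted. To decide it, one has to know the whole of $\Mm(\Phi,\alpha)$ for two deformation equivalent structures. We do this in an example with full holonomy.

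\subsection*{Main Results and implication}
\begin{theorem}[Theorems \ref{thm:one}, \ref{thm:zero} and \ref{thm:vanish}]\label{Main}
There exist a compact simply connected 8-manifold $M$, a class $\alpha\in H_4(M;\Z)$ and a path component $\mathcal X$ of the space of torsion-free $\Sp$-structures on $M$ with holonomy $\Sp$ such that the following hold.
\begin{enumerate}
\item For some $\Phi_0\in\mathcal X$, the set $\Mm(\Phi_0,\alpha)$ has exactly one element. It is an embedded nondegenerate Cayley submanifold $N\cong S^1\times S^3$ with multiplicity one.
\item For some $\Phi_1\in\mathcal X$, the set $\Mm(\Phi_1,\alpha)$ is empty.
\item For every $\beta\in H_4(M;\Z)$ with $\beta\cdot\alpha\ne0$, there is $\Phi\in\mathcal X$ with $\int_\beta\Phi<0$. For this $\Phi$ there is no Cayley current in the class $\beta$, and no $\Sp$-instanton on any ${\rm SU}(r)$-bundle whose second Chern class is dual to $\beta$.
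\end{enumerate}
\end{theorem}

The manifold $M$ is the one which Joyce \cite{J1} obtained from a hypersurface of degree 12 in $\C\PP^5_{1,1,1,1,4,4}$.

By (1) and (2), the number of Cayley submanifolds in a homology class is not a deformation invariant, for any choice of signs and even modulo 2. Both moduli spaces are compact and regular and contain no singular object. Hence no correction term attached to singular or multiply covered representatives of $\alpha$ can repair the count. A generic perturbation does not help either (Remark \ref{rem:tame}).

These two statements leave room for a modified count, for example one which gives $N$ the weight zero. Statement (3) limits what such a count can see. Any deformation invariant which is zero for an empty moduli space vanishes on every class outside the hyperplane $\alpha^\perp$.

\subsection*{Ideas used in the proof}
The manifold $M$ is a resolution of $Y/\sigma$, where $Y$ is a Calabi--Yau 4-orbifold and $\sigma$ is an antiholomorphic involution. We degenerate $Y$ so that it acquires a rational curve of double points, on which $\sigma$ is the antipodal map. The vanishing 3-spheres over the equator form a special Lagrangian $S^1\times S^3$. It has a one-dimensional space of deformations, which $\sigma$ reverses, so its quotient $N$ is rigid. Sphere bundles of this kind go back to \cite{KLMVW}. For isolated double points, special Lagrangian vanishing cycles were obtained by Hein and Sun \cite{HS}.

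Further singular points of a $\sigma$-invariant hypersurface come in conjugate pairs, so they occur only in real codimension two. We can therefore go around the degenerate hypersurface and reverse the sign of the period of $N$. This gives (2), and the Picard--Lefschetz formula gives (3).

Most of the work lies in (1), because the Ricci-flat metric is not explicit. We show that its nonflat blow-up limits near the equator are products of $\C$ with the conifold or with the Stenzel metric. Convexity of these models confines any competitor to a thin tube. A conservation law coming from the holomorphic volume form then forces it to equal $N$.

\subsection*{Organization of this paper}
Section \ref{sec:basic} recalls Cayley currents, the model spaces and Joyce's construction. In Section \ref{sec:deg} we construct the degeneration and $N$. Theorem \ref{Main} is proved in Section \ref{sec:main}. Appendix \ref{app:metric} determines the blow-up limits, and Appendix \ref{app:notation} lists the notation.

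\section{Basics on Cayley currents and $\Sp$-manifolds}\label{sec:basic}

\subsection{Cayley currents}
If $\Phi$ is torsion-free, a Cayley current $Z$ is stationary and has mass $\int_Z\Phi$. Denote its mass measure by $\|Z\|$. We use the following standard facts \cite{Simon, White}. In (C2) and (C3), $Z_i$ are Cayley currents for torsion-free structures which converge smoothly on compact sets.
\begin{enumerate}
\item[(C1)] If $p\in\spt Z$, and $B(p,r)$ has curvature bounded by $r^{-2}$ and volume at least $\kappa r^8$, then $\|Z\|(B(p,r))\ge c(\kappa)r^4$.
\item[(C2)] If the masses are locally bounded, a subsequence of $Z_i$ converges to a Cayley current, together with the mass measures and supports. The convergence is smooth wherever the limit is smooth with multiplicity one (Allard's theorem).
\item[(C3)] Without any mass bound, let $S$ be a Hausdorff limit of $\spt Z_i$. If $f$ is smooth and $f|_S$ has a local maximum at $p$, then $\nabla^2f$ has nonpositive trace on some 4-plane at $p$.
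\end{enumerate}

A Calabi--Yau 4-fold $(Y,\om,\Om)$ has the torsion-free $\Sp$-structure $\Phi=\frac12\om^2+\Re\Om$. Special Lagrangian currents, which are those calibrated by $\Re\Om$, are Cayley. Conversely, if $Z$ is a compactly supported Cayley current and $\om$ is exact near $\spt Z$, then the mass of $Z$ is $\int_Z\Re\Om$, so $Z$ is special Lagrangian.

\subsection{The model spaces}
Set $Q_t=\{x\in\C^4\mid \sum x_j^2=t\}$. The conifold $Q_0$ has a Ricci-flat K\"ahler cone metric of volume density $16/27$. We equip $Q_1\cong T^*S^3$ with any constant multiple of the Stenzel metric. The sphere $S^3=Q_1\cap\R^4$ is special Lagrangian of some phase.

The \emph{core} of $\C\times Q_0$ is $\C\times\{0\}$, and the core of $\C\times Q_1$ is $\C\times S^3$. Let $\varrho$ be the squared distance to the core. Outside the core, $\nabla^2\varrho$ is positive definite along the second factor. This is clear for the cone and is proved in \cite{TW} for the Stenzel metric. Given a linear coordinate $z$ on $\C$, we call $\{\Im z=c\}\times S^3$ a \emph{sheet}.

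\begin{lemma}\label{lem:model}
\begin{enumerate}
\item Let $S$ be a closed subset of $\C\times Q_0$ or $\C\times Q_1$ which satisfies the conclusion of {\rm (C3)} outside the core. If $\varrho$ is bounded on $S$, then $S$ lies in the core.
\item Give $\C\times Q_1$ a parallel $\Sp$-structure for which the sheets are Cayley. If a stationary varifold in an open set consists of Cayley planes and is supported in the core, then its planes are tangent to the sheets. In particular, a Cayley current in $\{|\Im z|<R\}$, $R\le\infty$, which is supported in the core is a locally finite sum of sheets with positive integer multiplicities.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $\sup_S\varrho>0$. For small $\ep$, the function $\varrho-\ep|z|^2$ attains its maximum on $S$ at a point where $\varrho$ lies in a fixed compact subset of $(0,\infty)$. Every 4-plane meets the tangent space of the second factor in dimension at least 2. Hence the trace of the Hessian is at least $c-C\ep>0$, a contradiction.

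(2) The first variation along $\chi\nabla\varrho$, for a cut-off function $\chi\ge0$, shows that the planes are tangent to the core. Two 4-planes in a 5-space share a 3-plane, and a 3-plane lies in exactly one Cayley plane. Hence the planes are tangent to the sheets. The last statement follows because the current is closed and integral.
\end{proof}

\subsection{Joyce's construction}
Let $\PP=\C\PP^5_{1,1,1,1,4,4}$, with coordinates $z_0,z_1,z_2,z_3,u,v$, and set
\[
\sigma(z_0,z_1,z_2,z_3,u,v)=(\bar z_1,-\bar z_0,\bar z_3,-\bar z_2,\bar u,\bar v).
\]
This is an involution of $\PP$. It covers a free involution of $\C\PP^3$, so it has no fixed point in $\PP^\circ=\{(z_0,\dots,z_3)\ne0\}$. A polynomial $F$ of degree 12 is \emph{$\sigma$-real} if $F\circ\sigma=\bar F$. Let $\Ff$ be the real affine space of $\sigma$-real polynomials with
\[
F(0,0,0,0,u,v)=-u(u^2-v^2).
\]
Set $Y_F=\{F=0\}$, and let $\Ff^\circ\subset\Ff$ consist of those $F$ for which $Y_F^\circ=Y_F\cap\PP^\circ$ is nonsingular. For $F\in\Ff^\circ$, the orbifold $Y_F$ has three singular points, of type $\C^4/\langle i\rangle$. They are exactly the fixed points of $\sigma$ on $Y_F$.

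\begin{lemma}\label{lem:codim}
The set $\Ff\setminus\Ff^\circ$ has real codimension at least 2. For $y\in\PP^\circ$, a generic element of $\Ff$ which is singular at $y$ has no singular point in $\PP^\circ\setminus\{y,\sigma y\}$.
\end{lemma}
\begin{proof}
Consider the complex polynomials of degree 12 without cubic terms in $u,v$. Let $l(z)$ be a linear form vanishing at $\sigma y$ but not at $y$. The polynomials $l^{11}z_j$, $l^8u$, $l^8v$ span the 1-jets at $y$ and have zero 1-jet at $\sigma y$. Thus the 1-jets at $y$ and $\sigma y$ can be prescribed independently, and $\Ff$ surjects onto the 1-jets at $y$. These have real dimension 12, while $\dim_\R\PP=10$. This proves the first statement.

For any third point $y'\in\PP^\circ$ there is a form $l'$ of degree 4 vanishing at $y$ and $\sigma y$ but not at $y'$. Indeed, take a product of linear forms if the three points have distinct images in $\C\PP^3$, and $u-f(z)$ or $v-f(z)$ otherwise. The polynomials $l'^2z_j^4$ and Bertini's theorem give the second statement.
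\end{proof}

Set $A=z_0z_1$. On $\{A\ne0\}$ we use the coordinates $\zeta\in\C/2\pi\Z$ and $x\in\C^4$ given by
\begin{equation}\label{eq:coord}
e^{i\zeta}=\frac{z_0}{z_1},\quad x_1=\frac u{A^2},\quad x_2=\frac v{A^2},\quad x_3+ix_4=\frac{z_2}{z_0},\quad x_3-ix_4=\frac{z_3}{z_1}.
\end{equation}
Then $\sigma(\zeta,x)=(\bar\zeta+\pi,\bar x)$. The form $\mu=A^6d\zeta\wedge dx$, where $dx=dx_1\wedge\dots\wedge dx_4$, extends to a generator of $K_\PP(12)$.

Let $\om_{FS}$ be the Fubini--Study form of the embedding of $\PP$ by $\Oo(4)$. For $F\in\Ff^\circ$, let $\om_F\in[\om_{FS}]$ be the Ricci-flat K\"ahler form on $Y_F$. Set $\Om_F=c_F\operatorname{Res}(\mu/F)$, where $c_F>0$ is fixed by $\om_F^4/4!=\Om_F\wedge\bar\Om_F/16$. Then $\sigma^*\om_F=-\om_F$ and $\sigma^*\Om_F=\bar\Om_F$, so $\Phi_F=\frac12\om_F^2+\Re\Om_F$ descends to $Y_F/\sigma$.

\begin{theorem}[{Joyce \cite[Sections 5 and 7]{J1}}]\label{thm:Joyce}
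Let $F$ vary along a smooth compact path in $\Ff^\circ$ and let $\ep>0$ be small. Replace neighborhoods of the three singular points of $Y_F/\sigma$ by the ALE space $X_2$ of \cite[Section 4.2]{J1}, scaled by $\ep$. The resulting manifold $M_{F,\ep}$ is simply connected and has a torsion-free structure $\Phi_{F,\ep}$ with holonomy $\Sp$. As $\ep\to0$, we have $\Phi_{F,\ep}\to\Phi_F$ uniformly on compact subsets of $Y_F^\circ/\sigma$, and the periods of $\Phi_{F,\ep}$ over cycles in the ALE pieces tend to $0$.
\end{theorem}

We need two complements. First, $\Phi_{F,\ep}$ depends continuously on $\ep$ and on the parameter of the path. Indeed, the approximate solutions can be chosen continuously, with uniform estimates. The correction is the limit of an iteration \cite[Chapter 13]{J2} in which each step solves $d\eta_j=d\psi(\eta_{j-1})$ for the unique anti-self-dual 4-form $\eta_j$ orthogonal to the harmonic forms. Each step is continuous in the data, the convergence is uniform, and elliptic regularity gives continuity of all derivatives. We trivialize the family $M_{F,\ep}$ along each path. A path in $\Ff^\circ$ thus gives a path of $\Sp$-structures on one manifold.

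Second, as $\ep\to0$ we may assume that the convergence is smooth on compact sets. The metrics are Ricci-flat with almost Euclidean small balls, so their curvatures are locally bounded by Anderson's $\ep$-regularity theorem. They therefore converge smoothly after pulling back by embeddings $\psi_\ep$ which are uniformly Lipschitz and tend uniformly to the identity. The parallel forms $\psi_\ep^*\Phi_{F,\ep}$ then subconverge smoothly, and their weak limit is $\Phi_F$.

\section{Some properties of a degeneration along a curve}\label{sec:deg}

\subsection{The family}
Let $\Lambda=\{z_2=z_3=u=v=0\}\cong\C\PP^1$, and let $\gamma\subset\Lambda$ be the equator $|z_0|=|z_1|$. Define two more involutions of $\PP$ by
\[
\rho=(\bar z_1,\bar z_0,\bar z_3,\bar z_2,\bar u,\bar v),\qquad
\tau=(\bar z_1,\bar z_0,-\bar z_3,-\bar z_2,\bar u,-\bar v).
\]
The three involutions commute. In the coordinates \eqref{eq:coord},
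\begin{equation}\label{eq:inv}
\sigma=(\bar\zeta+\pi,\bar x),\qquad \rho=(\bar\zeta,\bar x),\qquad \tau=(\bar\zeta,\bar x_1,-\bar x_2,-\bar x_3,-\bar x_4).
\end{equation}
Set $D=z_0z_1-z_2z_3$ and
\[
F_*=D^2(u^2+v^2)+D^5z_2z_3-u(u^2-v^2),\qquad G=D^6+\tfrac14(z_0^{12}+z_1^{12}).
\]
Both are real for all three involutions. The zeros of $G|_\Lambda$ are simple and do not lie on $\gamma$.

Let $\mathcal V$ be the space of polynomials of degree 12 which are real for all three involutions, vanish to second order on $\Lambda$, and have no cubic terms in $u,v$. Fix a generic $F_0\in F_*+\mathcal V$ close to $F_*$. For $t\in\R$ set $F_t=F_0-tG\in\Ff$, and write $Y_t,\om_t,\Om_t,c_t$ for the objects associated with $F_t$.

\begin{lemma}\label{lem:family}
The variety $Y_0$ has canonical singularities, and the singular set of $Y_0^\circ$ is $\Lambda$. We have $F_t\in\Ff^\circ$ for all small $t\ne0$.
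\end{lemma}
\begin{proof}
The maps $\sigma\rho$ and $\rho\tau$ only change signs of coordinates. Hence $\mathcal V\otimes\C$ contains $z_j^{10}z_2^2$, $z_j^{10}z_3^2$, $z_j^4u^2$ and $z_j^4v^2$ for all $j$. By Bertini's theorem, $Y_0^\circ\setminus\Lambda$ is nonsingular.

At each point of $\Lambda$, these monomials vary the four diagonal entries of the transverse Hessian independently. The determinant is a nonzero polynomial of degree one in each entry, so it is reduced. Its singular locus has codimension at least 2 and contains the matrices of rank at most 2. Hence the Hessian of $F_0$ has rank at least 3 everywhere on $\Lambda$, and rank 4 at the zeros of $G$. Each of these singular points thus has a surface section of type $A_1$. By Elkik's theorem it is a rational Gorenstein singularity, and so it is canonical.

Near a point of $\Lambda$ where $G\ne0$, the hypersurface $Y_t$ is a level set of $F_0/G$, whose only critical value there is $0$. Near a zero of $G$, choose coordinates $(w,x)$ with $F_0=\sum x_j^2$. Then $\partial_wF_t=-t\partial_wG\ne0$.
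\end{proof}

\begin{lemma}\label{lem:normal}
There are holomorphic coordinates $(\zeta,x)$ near $\gamma$, with $\gamma=\{\zeta\in\R/2\pi\Z,\ x=0\}$, in which \eqref{eq:inv} still holds and
\[
F_0/G=\textstyle\sum x_j^2,\qquad \mu/G=f_0(x)\,d\zeta\wedge dx,\qquad f_0(0)>0.
\]
\end{lemma}
\begin{proof}
In the coordinates \eqref{eq:coord}, we have $F_*/A^6=\sum x_j^2+O(|x|^3)$, and $G/A^6=1+\frac12\cos6\zeta$ on $\gamma$. Taylor's formula gives $F_0/G={}^txH(\zeta,x)x$, where $H$ is symmetric and close to a positive multiple of the identity near $\gamma$. Replace $x$ by $H^{1/2}x$. Then $\mu/G=f(\zeta,x)d\zeta\wedge dx$ with $f>0$ on $\gamma$.

Write $f=f_0(x)+\partial_\zeta k$, where $k$ has mean zero in $\zeta$, and replace $\zeta$ by $\zeta+k/f_0$. This is a diffeomorphism of $\gamma$, and hence a coordinate change near $\gamma$. Both changes commute with \eqref{eq:inv}.
\end{proof}

From now on we use these coordinates and write $\zeta=\zeta_1+i\zeta_2$. Fix $\delta>0$ so small that $U=\{|\zeta_2|<4\delta,\ |x|<\delta\}$ is relatively compact in the chart. Then $U_t=U\cap Y_t$ is the product of an annulus with an open subset of $Q_t$, and on it
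\begin{equation}\label{eq:product}
\Om_t=d\zeta\wedge\Theta,\qquad \Theta=\pm c_tf_0(x)\frac{dx}{d(\sum x_j^2)}.
\end{equation}
The sign is fixed by the convention for the residue. The form $\Theta$ is pulled back from $Q_t$, so it is closed.

\subsection{The Cayley submanifold and a dual cycle}
For small $t>0$, set
\[
L_t=\{\zeta_2=0,\ x\in\R^4\}\cap U_t,\qquad N=L_t/\sigma\cong(\R/\pi\Z)\times S^3 .
\]
Orient the sphere $\sqrt t\,S^3\subset Q_t$ so that $P=\int_{\sqrt tS^3}\Theta$ is positive. Then
\begin{equation}\label{eq:P}
P=c_t\bigl(\pi^2f_0(0)t+o(t)\bigr).
\end{equation}

\begin{lemma}\label{lem:nondeg}
The submanifold $L_t$ is special Lagrangian with volume $2\pi P$, and $N$ is a nondegenerate Cayley submanifold of $Y_t^\circ/\sigma$.
\end{lemma}
\begin{proof}
The first statement holds because $L_t$ is fixed by $\rho$, and $\rho^*\om_t=-\om_t$, $\rho^*\Om_t=\bar\Om_t$. An infinitesimal Cayley deformation of $N$ lifts to a $\sigma$-invariant normal field $\nu$ on $L_t$ for which the second variation of volume vanishes. By McLean's formula \cite{McLean}, $\eta=i(\nu)\om_t$ is a harmonic 1-form. It satisfies $\sigma^*\eta=-\eta$, while $\sigma$ acts trivially on $H^1(L_t)$. Hence $\eta=0$. The index is $\frac12(\chi(N)+\operatorname{sign}(N))-N\cdot N=0$, so the cokernel also vanishes.
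\end{proof}

\begin{lemma}\label{lem:W}
There is a $\sigma$-invariant closed 4-manifold $W_t\subset Y_t^\circ$ such that the intersection number of $N$ and $W_t/\sigma$ is $1$ modulo 2. All the $W_t$ lie in a fixed compact subset of $\PP^\circ$ which meets $\Lambda$ only in $\gamma$.
\end{lemma}
\begin{proof}
A point of $\Fix\tau\cap\PP^\circ$ can be written as $(z_0,\bar z_0,z_2,-\bar z_2,u,iv')$ with $u,v'\in\R$ and $|z_0|^2+|z_2|^2=1$. This is unique up to the sign of $(z_0,z_2)$. At such a point $D=1$, $G\ge\frac12$ and
\[
F_*=u^2-v'^2-|z_2|^2-u(u^2+v'^2).
\]
Since $F_0-F_*\in\mathcal V$ is small, $F_0\le2u^2-u^3-\frac12v'^2$ where $u\ge0$. On $W_t=Y_t^\circ\cap\Fix\tau\cap\{u\ge0\}$ we have $F_0=tG>0$, so $0<u<2$ and $v'$ is bounded. Thus $W_t$ is a compact and open subset of the 4-manifold $Y_t^\circ\cap\Fix\tau$. It is $\sigma$-invariant, and $\Fix\tau\cap\Lambda=\gamma$.

By \eqref{eq:inv}, $L_t$ and $W_t$ meet cleanly in the circle $\{\zeta_2=0,\ x=(\sqrt t,0,0,0)\}$. The excess bundle $TY_t/(TL_t+TW_t)$ is spanned by $\partial/\partial\zeta_2$, which $\sigma$ reverses. In the quotient it is the M\"obius bundle, whose Euler number is odd.
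\end{proof}

\subsection{Blow-up limits}
Set $s=t^{1/3}$. For $p$ near $U_t$, let $r(p)$ be the largest $r\le r_0$ such that the curvature of $\om_t$ is bounded by $r^{-2}$ on $B(p,r)$. Here $r_0$ is a small fixed constant. A \emph{blow-up limit at $p_t\in U_t$ at scale $r_t\to0$} is a pointed Gromov--Hausdorff limit of $(Y_t,r_t^{-2}\om_t,p_t)$ along a sequence $t\to0^+$. We pass to subsequences without comment. The following is proved in Appendix \ref{app:metric}.

\begin{proposition}\label{prop:metric}
\begin{enumerate}
\item The metrics $\om_t$ are uniformly noncollapsed and satisfy $\om_t\ge c\,\om_{FS}$. They are bounded in $C^\infty$ on compact subsets of $\PP^\circ\setminus\Lambda$. We have $P\asymp s^3$. On $U_t$, the form $\om_t$ is exact, $|d\zeta|\asymp1$ and $r\ge cs$.
\item Every blow-up limit is $\C^4$, $\C\times Q_0$ or $\C\times Q_1$. The convergence is smooth away from the singular set.
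\item If the limit is $\C\times Q_1$, then $r_t\asymp s$, and $(\zeta-\zeta(p_t))/r_t$ converges to a linear coordinate $z$ on $\C$. Moreover, $r_t^{-3}\Theta$ converges to a parallel form on $Q_1$ which is real and positive on $S^3$, with integral $\lim r_t^{-3}P$. In particular, the sheets are Cayley.
\item If the limits at $p_t$ and at $p_t'$ at scale $s$ are both $\C\times Q_1$, and $\zeta(p_t)-\zeta(p_t')=O(s)$, then $d(p_t,p_t')=O(s)$.
\end{enumerate}
\end{proposition}

\section{Moduli spaces of Cayley currents}\label{sec:main}

\subsection{Uniqueness on the orbifold}
\begin{proposition}\label{prop:unique}
Let $t>0$ be sufficiently small. Let $Z$ be a $\sigma$-invariant Cayley current in $Y_t^\circ$ of mass at most $3\pi P$ whose support meets $W_t$. Then $Z=L_t$ in a neighborhood of $L_t$.
\end{proposition}
\begin{proof}
Take any sequence $t\to0$ and such currents $Z=Z_t$. It suffices to prove the conclusion along a subsequence. The masses are $O(s^3)$. By (C1), $\spt Z$ leaves every compact subset of $\PP^\circ\setminus\Lambda$, and $r=O(s^{3/4})$ on $\spt Z\cap U_t$.

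\smallskip
\noindent\emph{Step 1. Let $p_t\in\spt Z\cap U_t$ with $|\zeta_2(p_t)|\le2\delta$. Then the limit at $p_t$ at scale $s$ is $\C\times Q_1$, and the limit of $\spt Z$ lies in the core.}

Choose $K_t\to\infty$ with $K_ts^{3/4}\to0$. Start at any $p\in\spt Z\cap U_t$ with $|\zeta_2|\le3\delta$. If $B(p,K_tr(p))$ contains a point of $\spt Z$ where $r>2r(p)$, move to that point, and repeat. The process stops at a point $q$, and the total distance travelled is $O(K_ts^{3/4})$, so $q\in U_t$.

The limit at $q$ at scale $r(q)$ is not flat, and its base point is regular. On the limit of $\spt Z$ the curvature scale is at most $2$, so $\varrho$ is bounded there. By Lemma \ref{lem:model} (1), the base point lies in the core. Hence the limit is $\C\times Q_1$, and $r(p)\le r(q)=O(s)$.

Thus $r\asymp s$ on $\spt Z\cap U_t\cap\{|\zeta_2|\le3\delta\}$. The limit at $p_t$ at scale $s$ is therefore smooth and not flat, and Lemma \ref{lem:model} (1) applies again.

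\smallskip
\noindent\emph{Step 2. There is $c\in[\delta,2\delta]$ such that $\spt Z\cap U_t$ avoids $\{\zeta_2=c\}$.}

Suppose not. There are about $\delta/2s$ disjoint strips $\{|\zeta_2-c|<s\}$ with $c\in[\delta,2\delta]$, and one of them has mass $O(s^4)$. Blow up at scale $s$ at a point of $\spt Z$ on its middle level. By (C1), (C2) and Step 1, we obtain a nonzero Cayley current of finite mass in $\{|\Im z|<1\}$ which is supported in the core. By Lemma \ref{lem:model} (2) it contains a sheet. But a sheet has infinite volume, a contradiction.

By $\sigma$-invariance, the level $-c$ is also avoided. Hence the restriction $Z'$ of $Z$ to $U_t\cap\{|\zeta_2|<c\}$ is closed, compactly supported and $\sigma$-invariant. It is nonzero, because the points of $\spt Z\cap W_t$ approach $\gamma$ by Lemma \ref{lem:W}. It is special Lagrangian because $\om_t$ is exact on $U_t$. Its class in $H_4(U_t;\Z)=\Z[L_t]$ is $m[L_t]$, where $0<2\pi Pm\le3\pi P$. Hence $m=1$. For every Lipschitz function $\chi$ of $\zeta_1$, the form $\chi\,d\zeta_1\wedge\Theta$ is closed, and so
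\begin{equation}\label{eq:flux}
\int_{Z'}\chi\,d\zeta_1\wedge\Theta=P\int_0^{2\pi}\chi\,d\zeta_1 .
\end{equation}

\smallskip
\noindent\emph{Step 3. At any $p_t\in\spt Z'$, the currents $Z'$ converge smoothly at scale $s$ to a single sheet. The whole slice $Z'_a=Z'\cap\{\zeta_1=a\}$ through $p_t$ converges to $\{0\}\times S^3$.}

Let $\kappa$ be the absolute value of $d\zeta_2\wedge\Im\Theta$ on the unit tangent 4-vector of $Z'$. There are $\ep_t\to0$ such that
\begin{equation}\label{eq:tilt}
\int_{B(p,s)}\kappa\,d\|Z'\|\le\ep_t\|Z'\|(B(p,2s))\qquad\text{for all }p\in\spt Z'.
\end{equation}
Indeed, for any sequence of points $p$, rescale by $s$ and normalize the mass in $B(p,2s)$ to be one. The limit is a stationary varifold of Cayley planes supported in the core. By Lemma \ref{lem:model} (2), $\kappa$ vanishes on it.

Set $a=\zeta_1(p_t)$ and $\chi=\exp(-|\zeta_1-a|/s)$, using the distance in $\R/2\pi\Z$. This function varies by a bounded factor on each ball $B(p,2s)$. Cover $\spt Z'$ by balls $B(p,s)$ whose doubles have bounded overlap. Since $\Re\Om_t=d\zeta_1\wedge\Re\Theta-d\zeta_2\wedge\Im\Theta$, equations \eqref{eq:flux} and \eqref{eq:tilt} give
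\[
\int\chi\,d\|Z'\|\le2Ps+C\ep_t\int\chi\,d\|Z'\|.
\]
Hence $\int\chi\,d\|Z'\|\le(2+o(1))Ps$.

In particular the rescaled masses are locally bounded, and the limit is a sum of sheets. The sheet through the base point already contributes $(2+o(1))Ps$ to this integral. So it is the only sheet, and it has multiplicity one. By (C1), no point of $Z'_a$ lies at unbounded rescaled distance from $p_t$. Now (C2) gives the claim.

\smallskip
\noindent\emph{Step 4. We have $\zeta_2=o(s)$ uniformly on $Z'$.}

Set $b(a)=\int_{Z'_a}\zeta_2\Re\Theta$. The form $\Im\Om_t=d\zeta_2\wedge\Re\Theta+d\zeta_1\wedge\Im\Theta$ vanishes on $Z'$. By \eqref{eq:flux} and Stokes' theorem,
\[
0=\int_{Z'}\chi\,d\zeta_2\wedge\Re\Theta=-\int_0^{2\pi}\chi'(a)b(a)\,da
\]
for every $\chi$. Hence $b$ is constant. The $\sigma$-invariance gives $b(a+\pi)=-b(a)$, so $b=0$. By Step 3, $\Re\Theta$ is positive on $Z'_a$, and the oscillation of $\zeta_2$ on $Z'_a$ is $o(s)$. This proves the claim.

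\smallskip
\noindent\emph{Step 5. We have $Z'=L_t$.}

The previous steps also apply to $L_t$. By Step 4 and Proposition \ref{prop:metric} (4), the slices of $Z'$ and $L_t$ at the same $a$ are at distance $O(s)$. They therefore appear in the same blow-up limit, where $Z'$ and $L_t$ converge to the same sheet. Thus $Z'$ is a normal graph over $L_t$ whose $C^1$ norm in the metric $s^{-2}\om_t$ tends to zero.

In this metric $L_t$ has uniformly bounded geometry. The exponential map and Moser's argument give a Weinstein neighborhood of uniform size, in which $\sigma$ acts as minus the cotangent lift. Hence $Z'$ is the graph of a $C^1$-small closed 1-form $\eta$ with $\sigma^*\eta=-\eta$. As in Lemma \ref{lem:nondeg}, its cohomology class vanishes, so $\eta=df$.

Both $f$ and $0$ solve the special Lagrangian equation. This equation involves only $df$ and $\nabla^2f$, and it is elliptic on the segment joining them. Subtracting, we see that $f$ solves a linear elliptic equation without zeroth order term on the closed manifold $L_t$. By the maximum principle, $f$ is constant.
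\end{proof}

\subsection{A moduli space with one point}
Fix $t>0$ as in Proposition \ref{prop:unique}. For small $\ep$, the submanifolds $N$ and $W_t/\sigma$ lie in $M=M_{F_t,\ep}$. Set $\alpha=[N]\in H_4(M;\Z)$.

\begin{theorem}\label{thm:one}
For all small $\ep$, the set $\Mm(\Phi_{F_t,\ep},\alpha)$ consists of one nondegenerate Cayley submanifold isotopic to $N$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:nondeg} and the implicit function theorem, there is a unique Cayley submanifold $N_\ep$ close to $N$ in $C^{1,1/2}$, and it is nondegenerate.

Take a sequence $\ep\to0$ and $Z_\ep\in\Mm(\Phi_{F_t,\ep},\alpha)$. The mass of $Z_\ep$ equals $\vol(N_\ep)$, which tends to $\pi P$. By Lemma \ref{lem:W}, $\spt Z_\ep$ meets $W_t/\sigma$. By (C2), $Z_\ep$ subconverges to a Cayley current in $Y_t^\circ/\sigma$ which has mass at most $\pi P$ and meets $W_t/\sigma$. Proposition \ref{prop:unique}, applied to its lift, shows that this limit equals $N$ near $N$. By (C2) again, $Z_\ep=N_\ep$ near $N$ for small $\ep$. Since $N_\ep$ accounts for the whole mass, $Z_\ep=N_\ep$.
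\end{proof}

Let $\Phi_0$ be one of these structures and let $\mathcal X$ be its path component. This proves Theorem \ref{Main} (1). Note that $\mathcal X$ contains $\Phi_{F_t,\ep}$ for all smaller $\ep$.

\subsection{Varying the $\Sp$-structure}
Let $\Bb\subset\Ff$ be a small ball about $F_0$. We may assume that $F_{\pm t}\in\Bb$. By Lemma \ref{lem:codim}, $\Bb^\circ=\Bb\cap\Ff^\circ$ is connected. For $F\in\Bb$, the Morse lemma with parameters gives coordinates $(\zeta,\xi)$ on a fixed neighborhood of $\gamma$, depending smoothly on $F$, in which
\[
F/G=\textstyle\sum\xi_j^2-h_F(\zeta).
\]
For $F=F_{\pm t}$, we have $\xi=x$ and $h_F=\pm t$.

Let $F\in\Bb^\circ$. Then $h_F$ has only simple zeros. Take a loop in the annulus which is homotopic to $\gamma$ and avoids them. The spheres $\sqrt{h_F(\zeta)}\,S^3$ over this loop form a 4-cycle in $Y_F^\circ$. It is oriented, since the antipodal map preserves the orientation of $S^3$. Its class $e$ does not depend on the loop, because a small loop around a zero gives a cycle in a coordinate ball of $Y_F$. Hence $e$ is preserved by parallel transport along all paths in $\Bb^\circ$. At $F_t$ it equals $[L_t]$.

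The form $\om_F$ is exact near these cycles, and $dx/d(\sum x_j^2)$ is homogeneous of degree 2. Hence, as in \eqref{eq:P},
\begin{equation}\label{eq:sign}
\int_e\Phi_{F_{\pm t}}=\pm2\pi^3c_{\pm t}f_0(0)\,t\,(1+o(1)).
\end{equation}

\begin{theorem}\label{thm:zero}
There is $\Phi_1\in\mathcal X$ with $\int_\alpha\Phi_1<0$. In particular, $\Mm(\Phi_1,\alpha)=\emptyset$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:Joyce} to a path from $F_t$ to $F_{-t}$ in $\Bb^\circ$. Along this path, $2\alpha$ is the image of $e$. Hence $\int_\alpha\Phi_{F_{-t},\ep}\to\frac12\int_e\Phi_{F_{-t}}<0$ as $\ep\to0$.
\end{proof}

\begin{remark}\label{rem:tame}
Both counts persist for all $\Sp$-structures $\Psi$ which are $C^\infty$-close to $\Phi_0$ or $\Phi_1$, whether or not they are torsion-free. Such a $\Psi$ is tamed by $\Phi_0$ or $\Phi_1$ in the sense of \cite{DS}. Near $\Phi_1$ this already excludes Cayley currents in the class $\alpha$. Near $\Phi_0$ it bounds their mass, and their mean curvature is bounded by $C|d\Psi|$. Then (C2) still holds, and the last part of the proof of Theorem \ref{thm:one} applies.
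\end{remark}

\begin{theorem}\label{thm:vanish}
If $\beta\in H_4(M;\Z)$ and $\beta\cdot\alpha\neq0$, there is $\Phi\in\mathcal X$ with $\int_\beta\Phi<0$.
\end{theorem}
\begin{proof}
The links of the singular points are rational homology spheres. So over $\mathbb Q$ we have $\beta=\beta'+\beta''$, where $\beta'$ comes from $Y_t^\circ/\sigma$ and $\beta''$ from the ALE pieces. Let $b\in H_4(Y_t^\circ;\mathbb Q)$ be the lift of $\beta'$. Then $m=b\cdot e\ne0$. By Theorem \ref{thm:Joyce}, it suffices to transport $b$ along a path in $\Ff^\circ$ to a class with negative period.

For $|a|$ slightly less than $1$, set $q_a=(z_0-az_1)(\bar az_0+z_1)$. Then $q_a\circ\sigma=-\bar q_a$, so $F=F_0-\lambda A^4q_aq_{a'}$ lies in $\Bb$ for small real $\lambda\neq0$. On $\Lambda$ we have $h_F=\lambda A^4q_aq_{a'}/G+O(\lambda^2)$. Hence $h_F$ has two zeros near $z_0/z_1=a,a'$, and two conjugate zeros on the other side of $\gamma$. The symmetric functions of the first two zeros are $C^1$-close to $(a+a',aa')$, so we can move these zeros along any prescribed compact path when $\lambda$ is small.

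Start with the zeros at $a$ and $-a$, and transport $b$ there inside $\Bb^\circ$. Move $-a$ to $a$ along either half of the circle of radius $|a|$. Each of the two paths ends at a hypersurface with ordinary double points at some $y$ and $\sigma y$. By Lemma \ref{lem:codim}, after a small perturbation the starting point and the paths lie in $\Bb^\circ$ except for their endpoints, where there are no other singular points in $\PP^\circ$.

The vanishing cycles $\delta_1,\delta_2$ at $y$ are the unions of the spheres $\sqrt{h_F}\,S^3$ over the two half circles. Those at $\sigma y$ are $\sigma_*\delta_1,\sigma_*\delta_2$. Hence
\[
\delta_1+\delta_2=e=\sigma_*e,\qquad \delta_j\cdot\delta_j=2,\qquad \delta_j\cdot e=\delta_j\cdot\sigma_*\delta_l=0 .
\]
Consider the loop in $\Bb^\circ$ which follows the $j$-th path, lets $F(y)$ turn once around $0$, and returns. By the Picard--Lefschetz formula, it acts as the product of the reflections in $\delta_j$ and $\sigma_*\delta_j$.

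Let $T$ be the action of the first loop followed by the second, and set $n=b\cdot\delta_1$. The reflections in $\delta_1$ and then $\delta_2$ send $b$ to $b+m\delta_1-(m+n)e$. This fixes $m$ and replaces $n$ by $n+2m$. Adding the conjugate contribution and iterating, we obtain
\[
T^kb=b+km(\delta_1+\sigma_*\delta_1)-2(kn+k^2m)e .
\]
Transport this class along a fixed path in $\Bb^\circ$ to $F=F_t$ or $F=F_{-t}$. By \eqref{eq:sign}, we can choose $F$ so that $m\int_e\Phi_F>0$. The period is then $-2k^2m\int_e\Phi_F+O(k)$, which is negative for large $k$.
\end{proof}

The Yang--Mills energy of a $\Sp$-instanton on an ${\rm SU}(r)$-bundle is $8\pi^2\int_Mc_2\wedge\Phi$, which cannot be negative. This completes the proof of Theorem \ref{Main}.

\appendix

\section{The blow-up limits of the Ricci-flat metrics}\label{app:metric}
In this appendix we prove Proposition \ref{prop:metric}. The estimates hold on any compact subset of the chart of Lemma \ref{lem:normal}, and so on sets slightly larger than $U_t$. We use the theory of noncollapsed limits of Einstein manifolds \cite{CC, CCT} freely. General results on bubbling for polarized manifolds are given in \cite{DSun, Sun}. Our $Y_t$ are orbifolds, so we argue directly.

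\subsection{Uniform estimates}
Write $\om_t=\om_{FS}+dd^c\varphi_t$. In a projective family with trivial relative canonical bundle whose central fiber has canonical singularities, the Ricci-flat potentials have uniformly bounded oscillation \cite[Theorem F]{DGG}. This applies here by Lemma \ref{lem:family}. The Chern--Lu inequality then gives $\om_t\ge c\,\om_{FS}$, and in particular $c_t\ge c$. Since the total volume is fixed, we also have $c_t\le C$. Hence $P\asymp s^3$ by \eqref{eq:P}.

The Monge--Amp\`ere equation now bounds $\om_t$ in $C^\infty$ on compact subsets of $\PP^\circ\setminus\Lambda$. So some ball of fixed radius has volume bounded below. The Bishop--Gromov inequality then bounds the diameter and gives noncollapsing.

Each $Y_t$ is a Gromov--Hausdorff limit of Ricci-flat K\"ahler metrics on its crepant resolution \cite{RZ}. Thus a limit $Y_\infty$ of the $Y_t$, and every blow-up limit, is also a noncollapsed limit of smooth Ricci-flat K\"ahler manifolds. The inclusions $Y_t\subset\PP$ converge to a Lipschitz map $\pi:Y_\infty\to Y_0$.

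\begin{lemma}\label{lem:fields}
The functions $|d\zeta|^2$ and $|\partial_\zeta|^2$ are subharmonic and uniformly bounded on $U_t$. Their product is at least $1$.
\end{lemma}
\begin{proof}
They are subharmonic by the Bochner formula, and the last statement is the Cauchy--Schwarz inequality. The bound on $|d\zeta|$ follows from $\om_t\ge c\,\om_{FS}$.

In the chart, $\om_t=dd^c\phi_t$ with $\phi_t$ uniformly bounded. By \eqref{eq:product}, $|\partial_\zeta|^2\om_t^4$ is a fixed multiple of $\om_t\wedge\Theta\wedge\bar\Theta$. For a cut-off function $\chi$, we have
\[
\Bigl|\int\chi\,\om_t\wedge\Theta\wedge\bar\Theta\Bigr|=\Bigl|\int\phi_t\,dd^c\chi\wedge\Theta\wedge\bar\Theta\Bigr|\le C\int\Om_t\wedge\bar\Om_t\le C,
\]
because only the term $\partial_\zeta\partial_{\bar\zeta}\chi$ contributes. The mean value inequality on balls of fixed radius then bounds $|\partial_\zeta|$.
\end{proof}

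\subsection{The volume density}
We use three facts about the normalized volume $\widehat{\vol}$ of an $n$-dimensional klt singularity.
\begin{enumerate}
\item[(V1)] $\widehat{\vol}=\inf\lct(\fa)^n\operatorname{mult}(\fa)$, where $\fa$ runs over the ideals primary to the maximal ideal \cite{Liu}.
\item[(V2)] For a Ricci-flat K\"ahler cone of volume density $\theta$, we have $\widehat{\vol}=n^n\theta$ \cite{LX}.
\item[(V3)] A singular 3-fold point has $\widehat{\vol}\le16$, with equality only for the ordinary double point \cite{LiuX}.
\end{enumerate}

\begin{lemma}\label{lem:density}
Let $y\in Y_\infty$ be a point such that $\pi(y)$ lies on $\Lambda$ and in the chart. Then the volume density $\theta$ at $y$ is at least $16/27$.
\end{lemma}
\begin{proof}
We follow the method of Donaldson and Sun \cite{DSun}. By Liu and Sz\'ekelyhidi \cite[Theorem 1 and Corollary 2]{LS}, the tangent cones at $y$ are normal affine varieties, and they all have the same countable set $\mathcal S$ of degrees of homogeneous holomorphic functions. Fix a tangent cone obtained from a sequence of dyadic radii. Let $d(k)$ be the dimension of its space of holomorphic functions of degree at most $k$. Then
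\begin{equation}\label{eq:Weyl}
d(k)\le(\theta+o(1))k^4/24 .
\end{equation}
Indeed, consider the Bergman function for the weight $e^{-R^2/2}$, where $R$ is the distance to the vertex. It is bounded, by the mean value inequality \cite[Lemma 4]{LS}. It is at most $(2\pi)^{-4}+o(1)$ at the center of a large, almost flat ball. As $k\to\infty$, a homogeneous function of degree at most $k$ has almost all of its weighted norm in $\{R^2\le(2+\ep)k\}$. Integrating over this set gives \eqref{eq:Weyl}.

For $f\in\Oo=\Oo_{Y_0,\pi(y)}$, set $\|f\|_r^2=r^{-8}\int_{B(y,r)}|f\circ\pi|^2$ and
\[
\fa_k=\{f\in\Oo\mid\|f\|_r=O(r^k)\text{ as }r\to0\}.
\]
By the mean value inequality we could equally use the supremum norm, so $\fa_j\fa_k\subset\fa_{j+k}$. Since $\pi$ is Lipschitz, these ideals have finite colength.

Let $k\notin\mathcal S$. For all small $r$, the inequality $\|f\|_{r/2}>2^{-k}\|f\|_r$ implies the same inequality with $r/2$ in place of $r$. Otherwise a normalized limit on a tangent cone would satisfy $\|f\|_1\le2^k$, $\|f\|_{1/2}=1$ and $\|f\|_{1/4}\le2^{-k}$. By logarithmic convexity it would be homogeneous of degree $k$, which is impossible.

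Let $E$ be a linear complement of $\fa_k$. Every nonzero $f\in E$ satisfies the inequality at some small dyadic radius, and hence at all smaller ones. By compactness of the unit sphere of $E$, this radius can be chosen uniformly. So $\|\cdot\|_r$-orthonormal bases of $E$ converge to orthonormal holomorphic functions of degree at most $k$ on our cone. Thus $\dim\Oo/\fa_k\le d(k)$. By \eqref{eq:Weyl} and the volume--multiplicity formula \cite[Theorem 3.8]{LM},
\[
\lim_{k\to\infty}\operatorname{mult}(\fa_k)/k^4\le\theta .
\]

By \eqref{eq:product}, no volume concentrates on $\Lambda$ in the chart. So near $\pi(y)$, the map $\pi$ pushes the measure of $Y_\infty$ forward to a multiple of the canonical volume form of $Y_0$. If $f_j$ generate $\fa_k$, Jensen's inequality gives $\int_{B(y,r)}(\sum|f_j|^2)^{-\lambda}\ge c\,r^{8-2k\lambda}$. Hence $\lct(\fa_k)\le4/k$. The germ of $Y_0$ at $\pi(y)$ is that of $\C\times Q_0$. Now (V1) and (V2) give $4^4\cdot16/27\le4^4\theta$.
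\end{proof}

By volume convergence and the Bishop--Gromov inequality, every ball in every blow-up limit has at least $16/27$ of the Euclidean volume.

\subsection{Proof of Proposition \ref{prop:metric}}
\begin{lemma}\label{lem:cone}
If a blow-up limit is a product $\C\times V$ with $V$ a metric cone, then $V$ is $\C^3$ or $Q_0$.
\end{lemma}
\begin{proof}
A tangent cone at a point off $\C\times\{0\}$ splits off $\R^3$. By \cite{CCT} it then splits off $\R^4$ and equals $\R^4\times\R^4/\Gamma$. Since $16/27>1/2$, the group $\Gamma$ is trivial. Hence $V$ is a Calabi--Yau cone with smooth link. By (V2) and (V3), it is flat or has an ordinary double point. In the second case its metric is the standard one, by the uniqueness of the volume-minimizing Reeb field and of the K\"ahler--Einstein metric on $\C\PP^1\times\C\PP^1$.
\end{proof}

\begin{proof}[Proof of {\rm (2)}]
Let $X$ be a limit at $p_t$ at scale $r_t$. The three functions
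\[
\sup_{B(p_t,R)}|d\zeta|^2,\qquad \sup_{B(p_t,R)}|\partial_\zeta|^2,\qquad R^{-8}\vol B(p_t,R)
\]
are bounded and monotone in $R$. So there are scales $R_t$ with $r_t\ll R_t\ll1$ such that, for each fixed $K$, all three vary by $o(1)$ on $[R_t/K,KR_t]$. Let $a$ and $b$ be the limits of the first two at $R_t$.

The limit $X'$ at scale $R_t$ is a metric cone. Apply the weak Harnack inequality to $\sup|d\zeta|^2-|d\zeta|^2$ and $\sup|\partial_\zeta|^2-|\partial_\zeta|^2$. It shows that $|d\zeta|^2\to a$ and $|\partial_\zeta|^2\to b$ locally in $L^1$ at this scale. By the Bochner formula, the limits of $d\zeta$ and $\partial_\zeta$ are parallel on the regular set. The functions $\zeta_1,\zeta_2$ are harmonic and have orthogonal gradients of equal length. Hence the Cheeger--Colding splitting theorem gives $X'=\C\times V'$, with the limit of $\zeta$ as a linear coordinate on $\C$.

If $V'=\C^3$, then $X=\C^4$. Otherwise $V'=Q_0$ by Lemma \ref{lem:cone}. This cone has no nonzero parallel vector field, so the limit of $\partial_\zeta$ is tangent to $\C$, and $ab=1$. On $B(p_t,R_t)$ we now have
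\[
|d\zeta|^2\le a+o(1),\qquad|\partial_\zeta|^2\le a^{-1}+o(1),\qquad|d\zeta|^2|\partial_\zeta|^2\ge1 .
\]
Hence both functions converge \emph{uniformly} to constants there. The splitting theorem therefore applies at the smaller scale $r_t$ as well. We obtain $X=\C\times V$, where the limit of $\zeta$ is a linear coordinate on $\C$ and the limit of $\partial_\zeta$ is tangent to $\C$.

The tangent cones of $X$, at points and at infinity, are again blow-up limits, so Lemma \ref{lem:cone} applies to them. If $V$ has a singular point, the densities there and at infinity are both $16/27$, and $V=Q_0$. If $V$ is smooth and not flat, it is a complete Calabi--Yau manifold with tangent cone $Q_0$ at infinity. It converges to this cone at a polynomial rate \cite{SZ}. By the classification of Conlon and Hein \cite{CH}, it is $Q_1$ with a Stenzel metric or a small resolution of $Q_0$. The latter contains a compact holomorphic curve, which is impossible because $\om_t$ is exact in the chart.
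\end{proof}

\begin{proof}[Proof of {\rm (3)} and {\rm (4)}]
Let $X=\C\times Q_1$. The fibers $\{\zeta=\zeta(p_t)+O(r_t)\}$ converge to copies of $Q_1$. Since $\Theta=i(\partial_\zeta)\Om_t$, the forms $r_t^{-3}\Theta$ converge to a nonzero parallel $(3,0)$-form on $Q_1$. This form has constant phase on $S^3$. By Moser's argument, $S^3$ is a smooth limit of embedded spheres $\Sigma_t$ in such a fiber which are Lagrangian for $\om_t$.

The fiber is an open subset of $Q_t$, on which $\om_t=dd^c\phi_t$. Take a regularized maximum of $\phi_t$ and $C_1|x|^2-C_2$, for suitable constants. This gives a K\"ahler form on all of $Q_t$ which equals $\om_t$ on a given compact subset of the fiber and is standard at infinity. By Moser's argument again, it is symplectomorphic to $T^*S^3$.

In $T^*S^3$, every embedded Lagrangian sphere generates $H_3$, and any two such spheres intersect \cite{FSS}. The first fact gives $\int_{\Sigma_t}\Theta=P$ for a suitable orientation. Hence $r_t^{-3}P$ converges to the nonzero integral of the limit form over $S^3$, which proves (3). Applying the second fact to the two spheres obtained from $p_t$ and $p_t'$ in a common fiber proves (4).
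\end{proof}

\begin{proof}[Proof of {\rm (1)}]
Only the bound $r\ge cs$ remains. Suppose that $r(p_t)/s\to0$. Select points as in Step 1 of Proposition \ref{prop:unique}, now moving whenever $r$ can be halved. We obtain a nonflat limit of bounded curvature at a scale $o(s)$. By (2) it is $\C\times Q_1$, which contradicts (3).
\end{proof}

\section{Notation}\label{app:notation}
\begin{center}
\begin{tabular}{|l|l|}
\hline
Notation & Meaning\\ \hline\hline
$\Mm(\Phi,\alpha)$ & The set of Cayley currents in the class $\alpha$\\
$\|Z\|$, $\spt Z$ & The mass measure and the support of a current\\
$\PP$, $\PP^\circ$ & $\C\PP^5_{1,1,1,1,4,4}$ and its smooth locus\\
$\sigma,\rho,\tau$ & The antiholomorphic involutions in \eqref{eq:inv}\\
$\Ff$, $\Ff^\circ$ & The $\sigma$-real equations, and those nonsingular on $\PP^\circ$\\
$\Lambda$, $\gamma$ & The singular curve of $Y_0$ and its equator\\
$Q_t$ & The quadric $\sum x_j^2=t$ in $\C^4$\\
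$L_t$, $N$, $W_t$ & The special Lagrangian, its quotient and the dual cycle\\
$\Theta$, $P$ & The 3-form in \eqref{eq:product} and its period\\
$s$, $r(p)$ & $t^{1/3}$ and the curvature scale at $p$\\
$a\asymp b$ & $C^{-1}b\le a\le Cb$ with $C$ independent of $t$\\
\hline
\end{tabular}
\end{center}

\end{document}
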